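\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumitem}
\setenumerate[1]{label=(\arabic*),itemsep=0pt}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[theo]{Example}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CT}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Nor}{\operatorname{Nor}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}\ }

\begin{document}
\title{Recognising Compact Graphs in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph is compact if all of its fractional automorphisms are convex combinations of automorphisms. This property was introduced by Tinhofer in 1986, and for the edgeless graph it is Birkhoff's theorem. It has been an open problem to characterise the compact graphs and to decide compactness efficiently.

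We determine all compact permutation groups. They are obtained by gluing basic groups of four types in a tree-like way. The types come from regular groups, generalised dihedral groups, symmetric groups, and one exceptional group of order $16$. As a consequence, we can decide in polynomial time whether the polytope of fractional automorphisms of a graph or matrix is integral.
\end{abstract}

\section{Introduction}

A \emph{fractional automorphism} of a graph with adjacency matrix $A$ is a doubly stochastic matrix $X$ with $XA=AX$. Fractional automorphisms are the linear algebraic counterpart of colour refinement \cite{tin91,rsu94,god97}. Grohe, Kersting, Mladenov, and Selman \cite{gkms} carried this correspondence over to matrices and showed that, for shrinking a linear program, fractional automorphisms can take the place of automorphisms. One would like to know when the relaxation is exact. A graph or matrix is \emph{compact} if its polytope of fractional automorphisms has only integral vertices \cite{tin86,bru88}. Isomorphism to a compact graph can be tested by computing one vertex of a polytope \cite{tin91}, but this presupposes that the graph is known to be compact.

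Compactness is in coNP. Arvind, K\"obler, Rattan, and Verbitsky \cite{akrv} proved that it is P-hard, and they record as open the problem of characterising the compact graphs and recognising them in polynomial time. We solve this problem.

\begin{theo}\label{theo:alg}
There is a polynomial time algorithm that decides whether a given graph, rational matrix, or permutation group is compact.
\end{theo}

\subsection*{Compact Groups}

We identify permutations with their matrices. A permutation group $\Gamma$ is \emph{compact} if every nonnegative matrix in the linear span of $\Gamma$ is a nonnegative combination of elements of $\Gamma$ \cite{ekp99}. Theorem~\ref{theo:alg} rests on a description of all such groups.

The \emph{core} of $\Gamma$ is the subgroup $X$ generated by the inclusion-minimal point stabilisers. We call $\Gamma$ \emph{basic} if its core is of one of the following types.
\begin{description}[itemsep=0pt]
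\item[Trivial:] $X=1$, that is, $\Gamma$ has a faithful regular orbit.
\item[Dihedral:] $X=N\cup\sigma N$, where $N$ is abelian, $|N|\ge3$, and the involution $\sigma$ inverts $N$. The minimal stabilisers are the groups $\gen{\sigma n}$ for $n\in N$.
\item[Quadric:] $X=\FF_2^2\times\FF_2^2$. The minimal stabilisers are the graphs of the six invertible linear maps of $\FF_2^2$.
\item[Symmetric:] $X=S_n$ with $n\ge4$. The minimal stabilisers are the $n$ natural subgroups $S_{n-1}$.
\end{description}

Two permutations, or two subgroups, are \emph{orthogonal} ($\perp$) if no point is moved by both. Let $C^\perp$ be the largest subgroup of $\Gamma$ orthogonal to $C$. A \emph{side} is a subgroup $C=C^{\perp\perp}$ such that $C$ and $C^\perp$ are nontrivial and $C\times C^\perp$ contains a point stabiliser. A \emph{branch} is a side whose distinct conjugates are pairwise orthogonal. Its \emph{local group} is the normaliser $\Nor(C)$ acting on the orbits of $C^\perp$. Its \emph{quotient} is $\Gamma$ acting on the orbits of the normal closure $C^*$ of $C$.

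\begin{theo}\label{theo:structure}
A permutation group is compact if and only if it is basic or has a branch whose local group is basic and whose quotient is compact.
\end{theo}

\begin{exa}
The automorphism group of a cycle of length at least $5$ is basic, with dihedral core. The group of two disjoint pentagons is not basic. But the group of one pentagon is a branch, with dihedral local group and a quotient of order $2$. So both graphs are compact. The group of the Petersen graph is not basic, and no two of its nontrivial elements are orthogonal. So this graph is not compact, as was shown in \cite{ekp99}.
\end{exa}

Most of the paper is devoted to showing that a compact group without sides is basic. The main tool is a matroid whose circuits are orbits of point stabilisers (Section~\ref{sec:matroid}). We use it in Section~\ref{sec:round} to treat groups without orthogonal elements. In Section~\ref{sec:orth} we show that orthogonal elements lead to a side or to a symmetric core. The classification of finite simple groups enters once, through a theorem of Guralnick and Perkinson \cite{gp06} quoted in Lemma~\ref{lem:max}.

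\subsection*{Related Work}

Trees and cycles are compact \cite{tin86}, and so are all graphs identified by colour refinement \cite{akrv}. Godsil \cite{god97} proved that regular compact graphs are generously transitive and showed how to recognise those of prime order. Evdokimov, Karpinski, and Ponomarenko \cite{ekp99} developed the theory of compact groups. They gave constructions and settled the cases of Frobenius groups and of Johnson and Hamming schemes. For a recent account, see \cite{bcgs26}.

The role of orthogonal elements in the geometry of permutation polytopes was described in \cite{gp06}. Our Gluing Lemma adapts Vorob'ev's \cite{vor62} argument for extending consistent marginals along a tree. The treatment of leaves and separators is modelled on Dirac's \cite{dir61} theory of chordal graphs. For abelian groups, related questions have been studied for cycle polytopes \cite{bg86}, compressed marginal polytopes \cite{sul06}, and chordal binary matroids \cite{do24}. In that language, the quadric core is the cycle space of $K_{3,3}$.

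\section{Preliminaries}

All groups are finite. We identify real functions on a group $\Gamma$ with elements of the group algebra, and we write $[S]$ for the indicator function of $S\subseteq\Gamma$.

\subsection{Systems}

A \emph{system} is a group $\Gamma$ with a nonempty family $\CH$ of subgroups, called \emph{stabilisers}, that is closed under conjugation and under taking overgroups. The group acts on the set $\Omega=\bigsqcup_{H\in\CH}\Gamma/H$ of \emph{points}, and $\supp A$ is the set of points moved by $A$. The system is \emph{faithful} if $\bigcap\CH=1$ and \emph{simplicial} if $1\in\CH$. A permutation group yields the system of all subgroups that contain a point stabiliser, and the notions of the introduction depend only on this system.

A \emph{cell} is a coset of a stabiliser. Let $V$ be the span of the indicator functions of the cells. A \emph{trade} is a function orthogonal to $V$, or equivalently, an element of the group algebra that acts as zero on $\RR^\Omega$. Both $V$ and the space of trades are two-sided ideals. Note that $a\perp b$ if and only if every stabiliser contains $a$ or $b$, if and only if $(1-a)(1-b)$ is a trade.

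The system is \emph{compact} if every nonnegative function in $V$ is a nonnegative combination of cells. By cone duality, this holds if and only if every linear functional on $V$ that is nonnegative on the cells is given by a nonnegative function on $\Gamma$. For a permutation group, $V$ is spanned by the matrix entries, so this is the earlier definition. In a compact system, every subgroup $H$ with $[H]\in V$ is a stabiliser.

A subgroup $F$ is \emph{closed} if it contains every element that maps each $F$-orbit on $\Omega$ to itself. Stabilisers are closed, and so are the subgroups fixing a set of points or a vector in $\RR^\Omega$, and intersections of these. There are three ways to obtain smaller systems.
\begin{itemize}[itemsep=0pt]
\item A closed subgroup $F$ carries the system of all its subgroups that contain $H\cap F$ for some $H\in\CH$. This is the system we mean when we speak of the core or other properties of $F$. Its trades are the trades of $\Gamma$ supported in $F$. Orthogonality and closedness in $F$ are the same as in $\Gamma$, and the core of $F$ lies in the core of $\Gamma$. Each minimal stabiliser $Y$ of $F$ has a \emph{lift}, that is, a minimal $M\in\CH$ with $M\cap F=Y$.
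\item The \emph{restriction} to $G\in\CH$ consists of the stabilisers contained in $G$.
\item The \emph{quotient} by a normal subgroup $N$ consists of the $H/N$ with $N\le H\in\CH$. It is faithful if and only if $N$ is closed.
\end{itemize}
All three preserve compactness. For the last two this is immediate. For the first, $\Gamma\setminus F$ is a union of cells, and adding large multiples of them makes a function nonnegative outside $F$.

\begin{lem}\label{lem:closed}
In a faithful compact system, a product of pairwise orthogonal closed subgroups is closed.
\end{lem}
\begin{proof}
Let $g$ preserve the orbits of the product, let $A$ be a factor, and let $e=[A]/|A|$. Then $1+(g-1)(1-e)$ acts as the permutation that agrees with $g$ on $\supp A$ and fixes all other points. By compactness this permutation belongs to $\Gamma$, and hence to $A$.
\end{proof}

A subgroup $A$ is \emph{connected} if $A\le C_1C_2$ with $C_1\perp C_2$ implies $A\le C_1$ or $A\le C_2$. A closed subgroup that contains $ab$, where $a\perp b$, contains $a$ and $b$. So every closed subgroup is uniquely a product of pairwise orthogonal nontrivial connected closed subgroups, its \emph{components}. A faithful system is \emph{prime} if all stabilisers are connected. It is \emph{round} if no two nontrivial elements are orthogonal.

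\subsection{Basic Systems}\label{sec:basic}

In any system with core $X$, the space $V$ is the direct sum of its restrictions to the cosets of $X$, and so is the space of trades. Thus compactness depends only on the core.

In a dihedral core we call the elements of $N$ \emph{rotations} and the others \emph{reflections}. The minimal cells are the pairs of a rotation and a reflection, and the trades are the multiples of $[N]-[\sigma N]$. So the core is compact. It is round, and its proper closed subgroups are simplicial.

A character of an elementary abelian $2$-group is \emph{missing} if it is a trade, and \emph{visible} otherwise. In a quadric core we call the minimal stabilisers \emph{lines}. They form two \emph{rulings} of three lines. Lines of the same ruling meet trivially. Lines of different rulings generate a \emph{plane} of order $8$. The six nontrivial characters that depend on only one factor $\FF_2^2$ are missing. The other nine nontrivial characters are visible, and their kernels are the planes. Two of these are \emph{collinear} if they are trivial on a common line; this gives a $3\times3$ grid. The cosets of the lines of one ruling span $V$, which consists of the $4\times4$ arrays with equal row and column sums. As all $24$ permutations of $\FF_2^2$ are affine, the core is compact by Birkhoff's theorem. It is round. The planes are dihedral cores, and all other proper closed subgroups are simplicial.

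A symmetric core is compact by Birkhoff's theorem. An element outside the core lies in no minimal stabiliser. Hence nontrivial orthogonal elements of a basic system can only lie in a symmetric core. Consequently,
\begin{equation}\label{eq:subnormal}
\text{no two nontrivial subnormal subgroups of a basic system are orthogonal.}
\end{equation}

The following lemma explains where dihedral groups come from.

\begin{lem}\label{lem:pair}
Let $\CT$ be a right ideal of the group algebra of a group $L$, with $[L]\in\CT$. Suppose that every nonnegative member of $\CT$ is a nonnegative combination of cosets of subgroups whose indicator functions lie in $\CT$. Suppose that $1\notin\CT$ and that the subgroup $N=\{n\in L\mid 1-n\in\CT\}$ is nontrivial. Then some involution $\sigma\notin N$ inverts $N$, the minimal subgroups $Y$ with $[Y]\in\CT$ are the groups $\gen{\sigma n}$ for $n\in N$, and the orthogonal complement of $\CT$ is spanned by the right translates of $[N]-[\sigma N]$.
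\end{lem}
\begin{proof}
Let $Y$ be minimal and $1\ne n\in N$. Then $n\notin Y$, as otherwise $[Y]+1-n$ has smaller support. The support of $[Y]-1+n$ contains a coset $Y'\ni n$ with $[Y']\in\CT$, and $[Y']-n+1=[Y]$ by minimality. Two cosets of the same size that differ in one element have at most two elements. So $Y=\{1,\sigma\}$, and $\{n,\sigma\}$ is a coset. Hence $\sigma n$ is an involution and $1+\sigma n\in\CT$. If $\{1,\sigma'\}$ is another minimal subgroup, then $\sigma-\sigma'\in\CT$, so $\sigma'\in\sigma N$. The last claim follows because the right cosets of the minimal subgroups span $\CT$.
\end{proof}

\section{Branches and Leaves}\label{sec:leaves}

In this section the system is faithful. Let $C$ be a branch with conjugates $C_1,\ldots,C_r$, and let $S_i=C_i\times C_i^\perp\in\CH$. A stabiliser that does not contain $C$ lies between $C^\perp$ and $\Nor(C)$. The local group of $C$ corresponds to the \emph{local system}, which is the restriction to $\Nor(C)$ modulo $C^\perp$. It is faithful, and we regard $C$ as one of its normal stabilisers.

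\begin{lem}[Gluing Lemma]\label{lem:glue}
The system $\Gamma$ is compact if and only if the local system of $C$ and the quotient $\Gamma/C^*$ are compact.
\end{lem}
\begin{proof}
We only need to prove the backward direction. Let $f\in V$ be nonnegative. Write $f=f_0+\sum_if_i$, where $f_0$ is a combination of left cosets of stabilisers containing $C^*$, and $f_i$ is a combination of left cosets of stabilisers not containing $C_i$. Then $f_i$ is right $C_i^\perp$-invariant. So $m_i(g):=\min_{c\in C_i}f_i(gc)$ is right $S_i$-invariant and lies in $V$. On each left coset of $\Nor(C_i)$, the function $f_i-m_i$ is a translate of a nonnegative function in the space $V$ of the local system of $C_i$. The function $f_0+\sum_im_i$ is the minimum of $f$ over the cosets of $C^*$, so it is a nonnegative function in the space $V$ of the quotient. Hence all these functions are nonnegative combinations of cells, and their sum is $f$.
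\end{proof}

If a stabiliser is a product of nontrivial orthogonal subgroups $A$ and $B$, then $A^{\perp\perp}$ is a side. So a system is prime if and only if it has no side. A \emph{leaf} is an inclusion-minimal side. If $C$ is a side, so is $C^\perp$. Thus a system that is not prime has at least two leaves.

\begin{lem}\label{lem:leaf}
Leaves are connected and pairwise orthogonal, and hence they are branches. The local system of a leaf is prime.
\end{lem}
\begin{proof}
A proper nontrivial orthogonal factor of a leaf would give a smaller side. Let $C\ne C'$ be leaves, $S=CC^\perp$ and $S'=C'C'^\perp$. If $C\le S'$ or $C'\le S$, then $C\perp C'$ by connectedness. Otherwise $C^\perp\le S'$ and $C'^\perp\le S$. Then $C^\perp\cap C'$ is an orthogonal factor of $S$. If it is nontrivial, then $C'\le C^\perp\le S$ by the minimality of $C'$, which we have excluded. So $C^\perp\le C'^\perp$, and by symmetry $C=C'$, a contradiction.

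Suppose that the local system of $C$ has a side $A$. As $C$ is a stabiliser there, we may assume $A\le C$. Let $B$ be the preimage in $\Nor(C)$ of the opposite side. Then $A\perp B$ in $\Gamma$, $AB\in\CH$, and $B>C^\perp$. So $A^{\perp\perp}$ is a side smaller than $C$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $C$ be a branch of a faithful compact system $\Gamma$. Then $\Gamma/C^*$ is faithful. If $B_1\perp B_2$ in $\Gamma/C^*$, then the preimage of $B_1B_2$ is a product of two orthogonal subgroups mapping onto $B_1$ and $B_2$. In particular, connected subgroups have connected images.
\end{lem}
\begin{proof}
The first claim follows from Lemma~\ref{lem:closed}. Let $I=\{i\mid B_1\not\le S_i/C^*\}$, so that $B_2\le S_i/C^*$ for $i\in I$. Take the elements over $B_1$ that are orthogonal to all $C_i$ with $i\notin I$, and the elements over $B_2$ that are orthogonal to all $C_i$ with $i\in I$.
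\end{proof}

By Lemmas~\ref{lem:glue} and~\ref{lem:leaf}, Theorem~\ref{theo:structure} is a consequence of the next theorem, which we prove in Sections~\ref{sec:matroid}--\ref{sec:orth}.

\begin{theo}\label{theo:prime}
Every prime compact system is basic.
\end{theo}

\section{Compactness in Polynomial Time}

\begin{proof}[Proof of Theorem~\ref{theo:alg}]
Suppose first that a permutation group $\Gamma$ is given by generators. We use the standard polynomial time algorithms for permutation groups \cite{ser03}. With them we can compute the minimal point stabilisers and the core and test whether $\Gamma$ is basic. If it is, we accept.

Otherwise we look for a leaf $C$. There is a point $x$ with $\Gamma_x\le C\times C^\perp$. If $C$ fixes $x$, then $C$ is a component of $\Gamma_x$. If not, then $\Gamma_x=C_x\times C^\perp$, and $C_x$ is connected by Lemma~\ref{lem:leaf}. So $C=B^\perp$, where $B$ is the product of all components of $\Gamma_x$, or of all but one. Components can be computed in polynomial time \cite{cj22}, so we obtain a polynomial list of candidates that includes all leaves. For each candidate we test whether it is a branch with basic local group. (The images of its support must be pairwise disjoint or equal, and then $\Nor(C)$ is a point stabiliser in the action on these images.) If no candidate passes, we reject, which is correct by Lemma~\ref{lem:leaf} and Theorem~\ref{theo:prime}. If one passes, we continue with its quotient, which has fewer points. This is correct by the Gluing Lemma.

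Now let $\Pi$ be the polytope of fractional automorphisms of a graph, or of a matrix $A$. In the latter case $\Pi$ consists of the direct sums $X\oplus Y$ of doubly stochastic matrices with $XA=AY$ \cite{gkms}. For all indices $i\le v$, consider the face of $\Pi$ on which the entries $(1,1),\ldots,(i-1,i-1)$ and $(i,v)$ equal $1$. If it is nonempty, we compute a vertex by linear programming, and we reject if the vertex is not integral. Otherwise the vertices found generate the automorphism group $\Gamma$. We compute the span of $\Gamma$, which is the algebra they generate, and the affine hull of $\Pi$. If $\Pi$ is not contained in the span, we reject. If it is, then $\Pi$ consists of all doubly stochastic matrices in the span, so it is integral if and only if $\Gamma$ is compact.
\end{proof}

\section{The Matroid of a Stabiliser}\label{sec:matroid}

Fix a compact system. A \emph{level} is a pair $(G,J)$, where $G\in\CH$, $J$ is a proper normal subgroup of $G$, and $H\cap G\le J$ for some $H\in\CH$. We call the left cosets of $G$ \emph{columns} and the left cosets of $J$ \emph{spots}. The set $O(T)$ of columns met by a cell $T=Hg$ is an orbit of $H$. The cell is \emph{thin} if it meets only one spot in some, and hence in each, of these columns. Then $\varphi_T:=[TJ]$ lies in $V$. Right multiplication by $G$ preserves thinness and $O(T)$, and it is transitive on the spots of each column. So we can always align two thin cells at a common column.

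\begin{lem}\label{lem:trace}
Let $\varphi\in V$ vanish outside a set $O$ of columns and be nonnegative on the columns in $R\subseteq O$. Then on $R$, it is a nonnegative combination of cells $T$ with $O(T)\subseteq O$. If $\varphi$ is supported on one spot in a column $z\in R$, then those of the cells that meet $z$ are thin.
\end{lem}
\begin{proof}
Add large multiples of the columns in $O\setminus R$ and use compactness.
\end{proof}

We need some matroid theory \cite{oxl11}. Two distinct intersecting circuits are \emph{adjacent} if their union has nullity $2$. The union then has a partition into $k\ge3$ parts whose complements are its circuits. A matroid is binary if and only if $k$ is always $3$, and then the symmetric difference of two circuits is a disjoint union of circuits. By Tutte's path theorem \cite{tut58}, any two circuits through an element $z$ are joined by a sequence of circuits through $z$ in which consecutive ones are adjacent.

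\begin{lem}\label{lem:matroid}
The minimal sets $O(T)$, for $T$ thin, are the circuits of a $\Gamma$-invariant matroid on the columns. For every thin $T$, the set $O(T)$ is a union of circuits. If $O,O'$ are adjacent circuits, then
\begin{enumerate}
\item $O\cup O'$ contains exactly three circuits, and it is not of the form $O(T)$ with $T$ thin;
\item for each thin $T$ with $O(T)=O$ there is a thin $T'$ with $O(T')=O'$ and $\varphi_{T'}=\varphi_T$ on $O\cap O'$.
\end{enumerate}
\end{lem}
\begin{proof}
Align two thin cells $T,T'$ at a column $z$, and apply Lemma~\ref{lem:trace} to $\varphi_T-\varphi_{T'}$ and a column in $O(T)\setminus O(T')$. This gives the circuit elimination axiom. Each $O(T)$ is an orbit containing a circuit, so it is a union of circuits.

Let $P_1,\ldots,P_k$ be the parts of $U=O\cup O'$, and let $T$ be thin with $P_i\cup P_j\subseteq O(T)\subseteq U$, where $i\neq j$. Subtract from $\varphi_T$ the function of a thin cell on $U\setminus P_i$, aligned at a column of $P_j$, and apply Lemma~\ref{lem:trace} with $R=P_i$. We obtain a thin cell on $U\setminus P_j$ whose function $\psi_{ij}$ agrees with $\varphi_T$ on $P_i$. So (2) follows from (1).

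If (1) fails, there is such a $T$ with $P_1\cup P_2\cup P_3\subseteq O(T)$. Let $f=\psi_{12}+\psi_{21}+\psi_{31}-\varphi_T$. Then $f$ is zero on $P_1$, one spot in each column of $P_2$, and a sum of two spots in each column of $P_3$. Lemma~\ref{lem:trace} gives a thin $T'$ on $U\setminus P_2$ if we first cancel $P_2$; here, as $f$ vanishes on $P_1$, it gives a thin $T'$ on $U\setminus P_1$ with $\varphi_{T'}\le f$ on $P_2\cup P_3$. Now $f-\varphi_{T'}$ is supported on the independent set $U\setminus(P_1\cup P_2)$ and is one spot in each column of $P_3$. This contradicts Lemma~\ref{lem:trace}.
\end{proof}

\begin{lem}\label{lem:classes}
Let $J=1$. Each connected component of the matroid is either a circuit, or a disjoint union of $t\ge3$ sets of equal size such that its circuits are the unions of two of these sets.
\end{lem}
\begin{proof}
In Lemma~\ref{lem:matroid}(2), $T\cap T'$ is a coset with $|O\cap O'|$ elements properly contained in $T$. So $|O\cap O'|\le|O|/2$, and it follows that the three parts of $O\cup O'$ have equal size. Hence all circuits of a component have the same size $h$. As the matroid is binary, two distinct intersecting circuits meet in $h/2$ columns, and their symmetric difference is a circuit. By counting, their union contains no further circuit, so they are adjacent.

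Suppose that circuits $O_1,O_2$ meet a circuit $O=O(T)$ in halves $A,B$ that are neither equal nor complementary. Then $O_3=O_1\triangle O_2$ is a circuit meeting $O$ in $A\triangle B$, so $|B\setminus A|=h/4$. Let $T_i$ be thin on $O_i$ and agree with $T$ on $O\cap O_i$. The function $[T_2]+[T_3]-[T_1]$ equals $2[T]$ on $B\setminus A$ and vanishes on the rest of $O$. It is supported on at most $h$ columns. By Lemma~\ref{lem:trace} these form a circuit, and this circuit meets $O$ in $h/4$ columns, a contradiction.

So in a component that is not a circuit, each circuit has a unique partition into halves, and the halves partition the component. If $P\cup Q$ and $P\cup R$ are circuits, so is $Q\cup R$. The claim follows by connectedness.
\end{proof}

We call the $t$ sets \emph{classes}. A component that is a circuit counts as one class. The group permutes the classes, and every circuit is a union of classes. The proof of the next lemma uses the device of the Lawrence lifting, which separates the positive and negative parts of a vector.

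\begin{lem}\label{lem:series}
Let the system be round. Let $K,L\in\CH$ with $K\cap L=1$ be such that $O(K)$ is a circuit at level $(L,1)$. Let $D$ be the subgroup of $K$ preserving the class of the column $L$. For each $d\in D\setminus\{1\}$ there is a subgroup $E_d=N_d\cup\sigma N_d$ of $L$, where $N_d\ne1$ and the involution $\sigma\notin N_d$ inverts $N_d$, such that the following hold with $\chi_d=[N_d]-[\sigma N_d]$.
\begin{enumerate}
\item The trades supported in $L\cup dL$ are spanned by the functions $(1-d)\chi_d\lambda$ for $\lambda\in L$.
\item $\sigma N_d$ is the set of all $\rho$ such that some $M\in\CH$ satisfies $M\cap L=\{1,\rho\}$ and $M\cap dL=\emptyset$.
\item Let $O$ be a circuit through $L$ and $n\in L$. There is a thin stabiliser $\tilde K$ with $O(\tilde K)=O$ and $dn\in\tilde K$ if and only if $n\in N_d$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $W$ be the restriction of $V$ to $L\cup dL$. It contains $(1+d)\lambda$ for all $\lambda\in L$. Let $\CT$ consist of the members of $W$ supported in $L$. By Lemma~\ref{lem:trace}, its nonnegative members are nonnegative combinations of sets $T\cap L$ with $T$ a cell missing $dL$. A thin cell meets both or neither of $L$ and $dL$, so $1\notin\CT$. The trades supported in $L\cup dL$ are the functions $(1-d)u$ with $u$ supported in $L$ and orthogonal to $\CT$.

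If $b\in L$ lies in every stabiliser missing $dL$, then $(1-d)(1-b)$ is a trade, so $b=1$ by roundness. Hence we can cover $L\setminus\{1\}$ by cells that miss $1$ and $dL$. Subtracting $[L]$, we find $f\ge0$ with $f(1)=0$ and $f-1\in\CT$. Then $f+d\in W$ is nonnegative. In its decomposition, a cell through $d$ is thin and meets $L$ in an element $a\ne1$. Thus $1-a\in\CT$. Lemma~\ref{lem:pair} now gives (1), (2), and the necessity in (3).

Let $n\in N_d$, and let $\varphi\in V$ restrict to $1+dn$. Extend $O\setminus\{L\}$ to a basis. The fundamental circuit of any other column outside the basis avoids $L$ and $dL$, and we use thin cells on it to make $\varphi$ vanish on that column. Then Lemma~\ref{lem:trace} yields $\tilde K$.
\end{proof}

\section{Round Systems}\label{sec:round}

From now on, $\Gamma$ is a counterexample to Theorem~\ref{theo:prime} of minimal order. In this section we assume that $\Gamma$ is round and derive a contradiction. Every proper closed subgroup is round, so its core is trivial, dihedral, or quadric.

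\subsection{Two Stabilisers Meet Trivially}

We first note that no stabiliser has order at most $2$. Clearly $1\notin\CH$. If $|K|=2$, choose $L\in\CH$ with $K\cap L=1$. Lemma~\ref{lem:classes} or Lemma~\ref{lem:series}(3) gives a second stabiliser of order $2$. Then Lemma~\ref{lem:pair}, applied to $V$, and roundness show that the core of $\Gamma$ is dihedral.

Choose $K,L\in\CH$ with $K\cap L=1$ and $|K|+|L|$ minimal. Then $K$ gives a circuit at level $(L,1)$ and $L$ gives a circuit at level $(K,1)$. We use the notation of Lemma~\ref{lem:series}. The subgroup $D$ has index at most $2$ in $K$, so $D\ne1$, and $DL$ is the group preserving the class of $L$. Everything also holds with $K$ and $L$ interchanged. In particular, $|K|,|L|\ge4$.

By Lemma~\ref{lem:series}(1), the trade $(1-d)\chi_d$ has minimal support. So by Section~\ref{sec:basic},
\begin{equation}\label{eq:good}
\text{if a proper closed subgroup contains $d$ and $E_d$, then so does its core, and $d^2=1$.}
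\end{equation}

\begin{lem}\label{lem:H}
Let $L<H\le DL$ with $H\ne\Gamma$, and let $X$ be the core of $H$. Either $K\cap H=\{1,d\}$ and $X=E_d\cup dE_d$ is dihedral, with reflections $\sigma N_d\cup dN_d$. Or $X$ is quadric, and $K\cap H$ and $L\cap X$ are lines of one ruling.
\end{lem}
\begin{proof}
By \eqref{eq:good}, $K\cap H\le X$. A dihedral core is the support of its only trade. In a quadric core, two stabilisers that meet trivially are lines of one ruling.
\end{proof}

\step{Case 1: $D=K$ and $KL\ne\Gamma$.}
By Lemma~\ref{lem:H}, $KL$ has a quadric core $X$, and $K$ is a line. So is a group $\tilde K\ne K$ from Lemma~\ref{lem:series}(3), and $K\cap\tilde K=1$. By minimality $|L|=4$, so $L$ is the third line of the ruling. These three lines span the space $V$ of $X$, so all six lines are stabilisers of $\Gamma$. Every stabiliser contains a line. So $X$ is the core of $\Gamma$, and $\Gamma$ is basic.

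\step{Case 2: $KL=\Gamma$.}
Then $D=K$, and the situation is symmetric in $K$ and $L$.

We claim that the hypothesis of \eqref{eq:good} holds for every $d\in K\setminus\{1\}$. Suppose it fails for $d$. Then $\gen{d,L}=\Gamma$. Let $x$ be the point $K$, with unit vector $e_x$. The vector $\chi_de_x$ is fixed by $d$ and has support $E_dx$. So $E_dx$ is a whole $\Gamma$-orbit, and $E_d=L$. The group $C$ fixing $\chi_d\RR^\Omega$ pointwise contains $d$ and $N_d$ and is normalised by $L$. Hence it has index $2$, and $C=KN_d$. For each $k\in K\setminus\{1\}$ the function $(1-k)\chi_d$ is a trade, so $\chi_d$ is a combination of translates of $\chi_k$.

Apply Lemma~\ref{lem:H} to $C$, with $K$ and $L$ interchanged. If the core of $C$ is quadric, then $N_d$ is a line, and $\chi_k$ is supported in $N_d$ for $k$ in the core. This is impossible, since $\chi_d$ is constant on $N_d$. So $N_d=\{1,n\}$, $|L|=4$, and $\chi_k=\chi_d$ for all $k$. The groups $\tilde K$ of Lemma~\ref{lem:series}(3) then have index $2$ in $C$ and trivial intersection. So $C$ is elementary abelian, and $n$ is central in $\Gamma$. For $w\in\Gamma/L$, the vector $\chi_de_w=2(e_w-\sigma e_w)$ is fixed by the transitive group $K$, so it is zero. Hence $L$ is normal and $K=\gen d$ has order $2$. This contradiction proves the claim.

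So $K$ and $L$ are elementary abelian, and $\Gamma$ is a $2$-group. Suppose that $|K|\ge8$. By Lemma~\ref{lem:H}, a subgroup of index $2$ containing $L$ has a quadric core $X$, and $|K|=8$. The core $X$ is normal in $\Gamma$, with lines $K_1=K\cap X$ and $L_1=L\cap X$. If $|L|=4$, then $L$ and a group $\tilde L\ne L$ from Lemma~\ref{lem:series}(3) are lines meeting trivially, contrary to minimality. So $|L|=8$ by symmetry, and $XK$ is a proper subgroup with core $X$.

Let $d\in K\setminus X$. By \eqref{eq:good}, $E_d\not\le XK$, so the set $\Sigma=\sigma N_d\setminus X$ is nonempty. A group $M$ as in Lemma~\ref{lem:series}(2) with $\rho\in\Sigma$ contains a line meeting $L_1$ trivially. So $O(M)$ is a union of $X$-orbits, and it consists of the columns in $XL$. Hence $\Sigma$ is the same for all four $d\in K\setminus X$. Fix $\rho\in\Sigma$. Then $\chi_d$ is determined by its restriction to $L_1$, and this restriction takes the value $1$ exactly on $\rho\Sigma$. This leaves $3$, $2$, or $1$ possibilities for $|\Sigma|=1$, $2$, or $4$, respectively. If $\chi_d=\chi_{d'}$ with $k=dd'\ne1$, then $(1-k)\chi_d$ is a trade, so the restriction is $\chi_k$. The $\chi_k$ for $k\in K_1\setminus\{1\}$ are the three distinct nontrivial characters of $L_1$. So a repetition requires $|\Sigma|=2$, and then only one possibility can repeat, and only once. This accounts for at most three elements $d$, a contradiction.

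Thus $|K|=|L|=4$ and $E_d=L$ for all $d$. By \eqref{eq:good}, each $L\cup dL$ is a subgroup. So $L$ is normal, as is $K$, and $\Gamma=K\times L$. Write the characters as pairs $(\alpha,\theta)$. Those with a trivial entry are visible. By Lemma~\ref{lem:series}(1), $\chi_d$ is the unique $\theta$ such that $(\alpha,\theta)$ is missing for both $\alpha$ with $\alpha(d)=-1$. If $d\mapsto\chi_d$ is injective, these six are the only missing characters. They are the nonsingular vectors of a hyperbolic quadratic form, so $\Gamma$ is a quadric core.

Otherwise there is a $\theta_0$ such that $(\alpha,\theta_0)$ is missing for all $\alpha\ne1$, and every other $\theta$ occurs in at most one missing character. The symmetric statement, for the involution in $\ker\theta_0$, gives an $\alpha_0$ such that $(\alpha_0,\theta)$ is missing for all $\theta\ne1$. So there are five missing characters. They identify $\Gamma$ with the vectors of even weight in $\FF_2^5$. The function with value $3$ at zero, $1$ at the five vectors of weight $4$, and $0$ elsewhere lies in $V$. Its support contains no subgroup of order greater than $2$, a contradiction.

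\step{Case 3: At both levels $(L,1)$ and $(K,1)$, the components are not circuits.}
Let $P_1,\ldots,P_t$ be the classes of a component at level $(L,1)$, with $L\in P_1$ and $O(K)=P_1\cup P_2$. Choose $d\in D\setminus\{1\}$, $n\in N_d\setminus\{1\}$, and a thin stabiliser $\tilde K\ni dn$ on $P_1\cup P_3$. Let $\tilde D=\tilde K\cap DL$. By Lemma~\ref{lem:H}, $K\cap\tilde K=D\cap\tilde D=1$. So $|L|\le|K|$, and by symmetry $|L|=|K|$. Hence $\tilde K$ gives a circuit at level $(K,1)$.

Let $H'=KD'$ be the group preserving the class of the column $K$ at that level, where $D'\le L$. It meets $\tilde K$ in a subgroup of index $2$, and its elements map $P_1$ to $P_1$ or $P_2$. Therefore $H'=K\tilde D$. Let $X$ be the core of $DL$.

Suppose that $X$ is dihedral. Then $|L|=4$, $X=L\cup dL$, and $D'=\gen n$, because $n\in H'\cap L$. By Lemma~\ref{lem:matroid}(2), at least two stabilisers of order $4$ contain $n$ and meet $K$ trivially. Each of them contains a reflection of $X$ other than $d$ and $dn$, and so it equals $L$. This is a contradiction.

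So $X$ is quadric, $|K|=|L|=8$, and $D,\tilde D,D'$ form a ruling. By minimality, none of these lines is a stabiliser. The proper subgroup $H'$ also has core $X$, so $K$ normalises $X$. By Lemma~\ref{lem:matroid}(2), for each $j>1$ there are thin stabilisers $K_j\ge D$ and $\tilde K_j\ge\tilde D$ on $P_1\cup P_j$. By the same argument, all $K_j$ normalise $X$. Together with $L$ they generate the group preserving the component, which has order $32t$. If this group were proper, its core would be $X$, and a lift of $D$ would be a thin stabiliser meeting the component only in $P_1$. So it is $\Gamma$, and $X$ is normal. The $K_j$ normalise $D$, the $\tilde K_j$ normalise $\tilde D$, each family generates a group transitive on the classes, and $DL$ normalises $D'$. So $\Gamma$ preserves $\{D,\tilde D\}$, and $D'$ is normal. By symmetry $D$ is normal, and hence so is $\tilde D$.

Let $Y\in\{D,\tilde D,D'\}$. Lemma~\ref{lem:pair}, applied to $\Gamma/Y$, gives a normal subgroup $G_Y\ge Y$ of $\Gamma$ and a character $\psi_Y\colon G_Y\to\{\pm1\}$. The translates of $\psi_Y$ span the $Y$-invariant trades, and $Y\gen\tau$ is a stabiliser of order $8$ if and only if $\psi_Y(\tau)=-1$. The group $G_Y$ is transitive on the $t$ classes of one of the two levels and has order at least $8(t-1)$. So $|G_Y|\ge8t$.

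There is an $x\in X\setminus Y$ with $x\notin G_Y$ or $\psi_Y(x)=1$. For any such $x$, the trade $\psi_Y(1+x)$ is nonzero and right invariant under the plane $Y\gen x$. A proper closed subgroup containing a plane has no such trade, as the plane is one of its stabilisers. Hence $G_Y\gen x=\Gamma$. So $G_Y$ has index at most $2$, and $X\cap G_Y>Y$.

Suppose that $X\notin\CH$. Then $\psi_Y$ is trivial on $X\cap G_Y$, and $G_Y=\Gamma$ for all three $Y$. So $[Y]-\frac14[X]\in V$, and hence $[K]-[D]+[\tilde D]\in V$. This function is nonnegative. A stabiliser in its support properly contains the line $\tilde D$. So a coset of $\tilde D$ lies in $K\setminus D$, which is a coset of $D$. This is absurd.

So $X\in\CH$. Then no $\psi_Y$ is $X$-invariant, so each takes the value $-1$ on $X$, and hence on every coset of $X$. Thus $\Gamma/X$ is elementary abelian, of order $2t>4$. Consider the restriction to a subgroup $H$ with $|H/X|=4$, and let $a\perp b$ be nontrivial there. We may assume $a\in X$. If $a\notin Y$, then $b$ lies in all stabilisers $Y\gen\tau\le H$, so $b\in Y$. Thus $a,b\in X$, and each of the three lines $Y$ contains $a$ or $b$, which is impossible. So the restriction is faithful and round, and hence basic. All its stabilisers contain a line of $X$, so its minimal stabilisers are the six lines. Then $D\in\CH$, a contradiction.

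\subsection{No Two Stabilisers Meet Trivially}

Now every proper stabiliser has a nontrivial core. Note that a proper closed normal subgroup is intransitive on some orbit, so it lies in a proper stabiliser.

\begin{lem}\label{lem:nocore}
Every proper closed normal subgroup is simplicial.
\end{lem}
\begin{proof}
Otherwise its core $X$ is nontrivial and normal. Let $M$ be a lift of a minimal stabiliser $Y$ of $X$. The core of $M$ and $X$ cannot lie in a common dihedral or quadric core, so $XM=\Gamma$. Let $G\ge X$ be a proper stabiliser. If $G$ has core $X$, we can choose $M$ with $M\cap G=Y$, and we get $G=X$. Otherwise $X$ is a plane in the core of $G$. We can choose $M$ so that $M\cap G$ is a line outside $X$, and we get that $G$ equals its quadric core.

We claim that we can choose $X$ to be a stabiliser of prime index. This is clear unless such a quadric $G$ exists and is not normal. Then $G/X$ is a maximal subgroup of order $2$, so $\Gamma/X$ is dihedral of order $2p$ for an odd prime $p$, and $X$ is central. So $M$ is a proper normal subgroup of order $4p$. Its core is not a plane, and we use it in place of $X$.

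Let $p$ be the index, so $|M|=p|Y|$, and $Y$ is normal in $M$ and contains a reflection of the core of $M$. This forces $X$ to be quadric, $p=2$, and $M$ to be a dihedral core of order $8$. The group $M$ normalises a plane $E>Y$, and then $ME$ is a quadric core. So $M$ is elementary abelian. Lifts of two lines of one ruling share an involution outside $X$, and it centralises $X$. Hence $\Gamma\cong\FF_2^5$, and $ME$ is a quadric core for every $Y$ and every plane $E>Y$.

Call one of the nine visible nontrivial characters of $X$ \emph{double} if both of its extensions to $\Gamma$ are visible; otherwise exactly one is. No three collinear characters are double, because no line is a stabiliser. Each of the nine characters $\pi$ has an extension whose kernel is a quadric core. So six pairs of missing characters of $\Gamma$ have this extension as their product. Two pairs lie over missing characters of $X$. Each of the four characters not collinear with $\pi$ gives one pair, unless it is double. Each of the two collinear triples through $\pi$ gives at most one pair, and none if one of its other two members is double. If there were three double characters, a suitable $\pi$ would have at most five pairs.

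So there are at most two double characters, and both are trivial on the intersection $\gen a$ of two suitable lines from different rulings. Only four visible characters of $\Gamma$ are nontrivial on $a$. An element $b\ne1$ of their common kernel is orthogonal to $a$, a contradiction.
\end{proof}

\begin{lem}\label{lem:simple}
There is no nontrivial proper closed normal subgroup. Hence $\Gamma$ acts faithfully on every nontrivial orbit.
\end{lem}
\begin{proof}
Let $A\ne1$ be a maximal one. Some stabiliser $M$ meets $A$ trivially, so $A\notin\CH$. The quotient $\Gamma/A$ is prime, by Lemma~\ref{lem:closed}, and it equals its core. So it is dihedral of order $2p$ for an odd prime $p$, or symmetric.

In the dihedral case, let $G,G'$ be the preimages of two subgroups of order $2$, and let $X$ be the core of $G$. Then $X\cap A=X\cap G'$ is a stabiliser of $X$ of index at most $2$. It is simplicial, so $X$ is dihedral and has a reflection in $A$. A lift of this reflection from $G$ has order at most $4$ and hence no nontrivial core, a contradiction.

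In the symmetric case, $M\cong S_{n-1}$ or $M\cong S_n$. As $M$ has a dihedral or quadric core, $n=4$ and $M\cong S_3$ is the core of $AM$. So exactly four stabilisers $M_1,\ldots,M_4$ meet $A$ trivially, and any two share an involution. Let $H$ be the preimage of $\gen{(12),(34)}$. The groups $M_i\cap H$ have order $2$, and only two of them are distinct. The sign function on $H$ is a trade. So $H$ has a dihedral core whose reflections lie outside $A$. Their lifts are among the $M_i$. So there are only two reflections, a contradiction.
\end{proof}

For the rest of this section, a \emph{core} is the core $X$ of a maximal proper stabiliser $G$, so that $G=\Nor(X)$. We write $N$ for its rotations and $N[2]=\{n\in N\mid n^2=1\}$, and we use $X',G',N'$ for another core.

\begin{lem}\label{lem:ti}
\begin{enumerate}
\item If $X$ normalises a nontrivial subgroup $B$ of a proper stabiliser, then $\Nor(B)\le G$.
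\item All cores are dihedral and nonabelian. So each proper stabiliser has the same core as any maximal one containing it.
\item If $X\ne X'$, then $X'\not\le G$, $N\cap N'=1$, and $X\cap G'$ commutes with $X'\cap G$. For $1\ne m\in N\cap G'$, the centraliser of $m$ in $N'$ is $N'\cap G$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The group preserving the set of fixed points of $B$ is proper and closed, and it contains $\Nor(B)$. Its core contains and normalises $X$. So this core lies in $G$ and equals $X$.

(2) Suppose that $X$ is abelian, and so elementary abelian. Let $X'\ne X$ be a conjugate. Then $X'\not\le G$, so $X\cap X'=1$ by (1). The nontrivial groups $A=X\cap G'$ and $A'=X'\cap G$ therefore commute. For $1\ne a\in A$, the group $[X',a]$ centralises $a$, so it lies in $A'$ by (1). Thus $X'$ normalises $AA'$, and so does $X$. This contradicts (1).

(3) If $X'\le G$, then $X'=X$ by (2). A common rotation generates a subgroup normal in both cores, so it is trivial by (1). The commutators in question lie in $N\cap N'$. The last claim follows from this and (1).
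\end{proof}

Fix a core $X$. If $X\notin\CH$, we work at level $(G,X)$. If $X\in\CH$ and $|N|$ is even, we work at a level $(X,J)$, where $J\ne N$ has index $2$. Let $z$ be the column containing $1$. A \emph{thin group} is a minimal stabiliser $H$ that is thin. Its \emph{trace} is $H\cap X$, and we denote its core by $X'$. Note that $X'\ne X$ and that the trace contains a reflection of $X$ and a reflection of $X'$.

\begin{lem}\label{lem:types}
\begin{enumerate}
\item No circuit contains all columns.
\item Suppose that $X\cap G'$ is abelian for every thin group. Let $e=2$ if all traces have order $2$, and $e=4$ otherwise. If $\sigma,\tau$ are reflections of $X$ in thin groups whose column sets are circuits, then $(\sigma\tau)^e=1$. Hence the exponent of $N$ divides $2e$.
\end{enumerate}
Part (2) also holds at a level $(G,J)$ with $J<X\notin\CH$, provided that (1) holds there.
\end{lem}
\begin{proof}
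(1) Suppose otherwise. Let $H$ be a thin group and $k\in H$ with $kz\ne z$. Consider the functions on $z$ that are constant on spots and extend to a member of $V$ vanishing on $kz$. By Lemma~\ref{lem:trace}, no single spot is among them. Let $u\ne0$ be constant on the spots of $z$ and orthogonal to them. As in Lemma~\ref{lem:series}, $(1-k)u$ is a trade, while $u$ is not. Since $u$ has sum zero, the group $C$ fixing $u\RR^\Omega$ pointwise is proper. It is closed and contains $k$. At level $(G,X)$ it contains $X$, so $k\in G$, a contradiction. At level $(X,J)$ we may take $u=[J]-[X\setminus J]$ for all $k$. So $C$ contains $H$ and is normal in $HX=\Gamma$, contrary to Lemma~\ref{lem:simple}.

(2) The relation $(\sigma\tau)^e=1$ is transitive. So by Tutte's path theorem we may assume that the two circuits $O,O'$ are equal or adjacent. Let $N_1\le N[2]$ be generated by the rotations in the two traces. We have
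\[
1+\tau\sigma\tau=(1+\tau)+(1+\tau)\sigma\tau-(1+\sigma)\tau .
\]
So by Lemma~\ref{lem:trace} there is a thin group $H''$ with columns in $O\cup O'$ and trace in $N_1\gen{\tau\sigma\tau}$. By Lemma~\ref{lem:matroid}(1), $O(H'')$ is $O$ or $O'$. By (1), $H''$ lies in a proper stabiliser with one of the two given groups, so it has the same core. Thus $\tau\sigma\tau$ commutes with $\sigma$ or $\tau$, and $(\sigma\tau)^4=1$. A trace of order $2$ equals $X\cap X'$. So if all traces have order $2$, then $\tau\sigma\tau\in\{\sigma,\tau\}$, and $(\sigma\tau)^2=1$. For the last claim, take $\tau=n\sigma n^{-1}$ with $n\in N$.
\end{proof}

\begin{lem}\label{lem:own}
All minimal stabilisers are cores, and any two of them meet in a group of order $2$.
\end{lem}
\begin{proof}
Call a core \emph{odd} or \emph{even} according to the parity of $|N|$.

\step{Step 1: Odd cores are stabilisers, and even cores have exponent dividing $8$.}
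Let $H$ be a thin group and $\sigma'\in X$ a reflection of $X'$. By Lemma~\ref{lem:ti}(3), $X\cap G'$ is abelian whenever $X\cap X'$ contains a reflection of $X$. This is the case if $H=X'$.

Let $X\notin\CH$. If $X$ is odd, then $\sigma'$ is a reflection of $X$ and the trace is $\gen{\sigma'}$, contrary to Lemma~\ref{lem:types}. So odd cores are stabilisers. If $X$ is even, $H\ne X'$, and $\sigma'\in N$, then $X'$ is even. An involution of $N'$ centralises $\sigma'$, so it lies in $G\cap H\le X$, and it is a reflection of $X$. So Lemma~\ref{lem:types} applies, and every core outside $\CH$ has exponent dividing $8$.

Let $X\in\CH$ be even, $H\ne X'$, and $\sigma'\in N$. Then $N'$ is a $2$-group. Every $1\ne m\in N\cap G'$ has the same centraliser $N'[2]\ne N'$ in $N'$ as $\sigma'$. An automorphism of odd order that centralises $N'[2]$ is trivial. If $m$ has order $4$, then $m^2$ centralises every element of order $4$. So $N\cap G'\le N[2]$, and Lemma~\ref{lem:types} applies again.

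An even core $X$ is thus a $2$-group fixing exactly one point of $\Gamma/G$. So $|\Gamma/G|$ is odd, and by Sylow's theorem all even cores are conjugate.

\step{Step 2: If a trace, or an intersection of two cores, has order greater than $2$, then $N$ is cyclic of order~$8$.}
By Lemma~\ref{lem:ti}(3) and Step 1, both cores $X,X'$ involved are even. If $X\notin\CH$, an involution of $N$ in the trace centralises an involution of $N'$, and the latter lies in $G\cap H\le X$. So in any case $|X\cap X'|>2$. Hence $X\cap X'=\{1,n,n',nn'\}$, where $n\in N$ is a reflection of $X'$ and $n'\in N'$ is a reflection of $X$. Then $N\cap G'=N[2]$, and each $1\ne m\in N[2]$ has centraliser $N'[2]$ in $N'$. So $y\cdot mym\in N'[2]$ for all $y\in N'$. If the exponent is $4$, it follows that $X'$ normalises $N[2]N'[2]$. So does $X$, contrary to Lemma~\ref{lem:ti}(1). If $y$ has order $8$, then every such $m$ inverts $y^2$, so $|N[2]|=2$.

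\step{Step 3: If $X\notin\CH$, no thin group is transitive on $Z=\Gamma/G$.}
The order of such a group $H$ is not divisible by $8$. So $H$ is an odd core of order $2|Z|$. Each of its reflections fixes exactly one point of $Z$ and lies in the core of that point. Let $\CC$ be the conjugacy class of these involutions, let $c=|\CC\cap X|\ge2$, and let each member of $\CC$ lie in $k$ conjugates of $H$. There are $kc$ conjugates, and any two share exactly one involution. So $|Z|(k-1)=kc-1$, and hence $|Z|<2c\le|X|$.

Some reflection $\sigma$ of $X$ fixes a second point of $Z$, so $\sigma\notin\CC$. Let $M$ be a lift of $\gen\sigma$ from $G$. Then $\sigma$ is a reflection of the core of $M$. An odd core shares a reflection with $H$, so all its reflections lie in $\CC$. Hence the core of $M$ is conjugate to $X$, and $|M|\ge2|X|$. So $M$ has an orbit of size at least $|X|$ on $Z$, a contradiction.

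\step{Step 4: No core has exponent $8$.}
Otherwise, by Lemma~\ref{lem:types} and Step 2, $N$ is cyclic of order $8$, and $G$ is the centraliser of its involution $n$. The two classes of reflections of $X$ generate subgroups $J_1,J_2$ of index $2$.

Let $X\in\CH$. At both levels $(X,J_i)$ there is a trace of order $4$. So every reflection of $X$ is the central involution of a conjugate $X'$, and then $n$ is a reflection of $X'$. This defines an $8$-regular graph on the conjugates of $X$. Any two conjugates have exactly one common reflection, and so exactly one common neighbour. But by the friendship theorem \cite{ers66}, a finite graph with this property has a vertex adjacent to all others, so it cannot be $8$-regular.

Let $X\notin\CH$. By Lemma~\ref{lem:types}, the reflections that occur on circuits at level $(G,X)$ lie in one class, say in $J_1$. So $(G,J_2)$ is a level. By Step 3 and Lemma~\ref{lem:types} it has a thin group $H$ with a trace of order $4$. The central involution $n'$ of its core lies in $J_2$, and it is a reflection in the core of every column of $O(H)$. Moreover, $|O(H)|=4$, because $n$ has four conjugates under $X'$ and also under $G'$. At level $(G,X)$, the set $O(H)$ contains the circuit of a thin group $H_1$. If $H_1$ has a trace of order $4$, its central involution $n''\in J_1$ is a reflection in the core of every column of $O(H_1)$. Then $n'n''\ne1$ is a rotation of two cores, which is impossible. Otherwise $|H_1|\le8$, so $H_1\cong S_3$ and $|O(H_1)|=3$. Then all four triples in $O(H)$ are circuits, contrary to Lemma~\ref{lem:matroid}(1).

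\step{Step 5: Cores of exponent $4$ are stabilisers.}
Suppose $X\notin\CH$. All traces have order $2$, so the reflections that occur on circuits commute. Among the thin groups whose reflection $\tau$ does not commute with them, choose $H$ with $O(H)$ minimal. Let $\sigma$ occur on a circuit through $z$ within $O(H)$. As in Lemma~\ref{lem:types}, there is a thin group with trace $\gen{\sigma\tau\sigma}$ and columns in $O(H)$. As $\sigma\tau\sigma$ does not commute with $\sigma$, its column set is $O(H)$. By Step 3 it has the same core as $H$. So $\sigma\tau\sigma=\tau$, a contradiction.
\end{proof}

To finish, let $K$ be a smallest stabiliser, of order $2m$. Distinct minimal cells share at most two elements. Suppose that $m$ minimal cells $T_i$ meet $K$ in disjoint pairs. Then $\sum_i[T_i]-[K]$ is nonnegative. Each minimal cell in its support has at least $2m$ elements. So it has exactly $2m$, and the $T_i$ partition it into pairs. Hence the $T_i$ are pairwise disjoint. In a dihedral core, any two disjoint minimal cells extend to a partition into minimal cells. We conclude that
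\begin{equation}\label{eq:disj}
\text{two minimal cells that meet a cell of size $2m$ in disjoint pairs are disjoint.}
\end{equation}

Suppose that three of the $T_i$ are left cosets of one stabiliser $L$. Let $T$ be a minimal cell in the support, and let $p\in T$ lie in one of these cosets. The cell $Kp$ meets all three. If $Kp\ne T$, then by \eqref{eq:disj} the pair $Kp\cap T$ meets three disjoint pairs. So $T=Kp$, and all $T_i$ lie in $KL$. If at most two of the cosets of $L$ in $KL$ are not among the $T_i$, it follows that all $T_i$ are left cosets of $L$.

Let $L$ be a lift of a reflection of $K$, and start with the $m$ cosets of $L$ in $KL$. If $m\ge5$, we replace two of them by cells that pair the same four elements of $K$ in the other way, and we get a contradiction. If $m=4$, we replace $L$ by any lift of the same reflection and see that lifts are unique. So $K$ has at most five conjugates. But $\Gamma$ acts faithfully and primitively on them, and no point stabiliser of such a group has a normal subgroup of order $8$.

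So $K\cong S_3$. A reflection lies in at most three conjugates of $K$, since these meet a conjugate not containing it in distinct reflections. So there are at most seven conjugates. The rotations of $K$ permute the others in orbits of size $3$, so there are four or seven. No point stabiliser of a primitive group of degree $7$ has a normal subgroup $S_3$. Hence $\Gamma=S_4$, with the four groups $S_3$ as minimal stabilisers. Then $(12)\perp(34)$, contrary to roundness.

\section{Systems with Orthogonal Elements}\label{sec:orth}

We now know that the minimal counterexample $\Gamma$ is not round. Throughout, $\Lambda$ denotes a faithful compact system of smaller order. It is basic or has leaves, and their local systems are basic.

\subsection{Orthogonal Normal Subgroups}

\begin{lem}\label{lem:sub}
Let $A\ne1$ be a subgroup of a basic system $(\Lambda,\CH)$, and let $\CH'\subseteq\CH$ be a compact system that includes every stabiliser not containing $A$. Then $\CH'=\CH$.
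\end{lem}
\begin{proof}
As $\CH'$ is closed under conjugation, this is clear for a trivial or symmetric core. In a dihedral core, $A$ lies in at most one minimal stabiliser, and the cosets of the others span $V$. In a quadric core, there are lines $R,R'$ from different rulings such that the other four lines are in $\CH'$. For $x$ in the core outside $RR'$, the function $[R]+[xR']$ lies in the span of their cosets, because it is orthogonal to the character with kernel $RR'$. The only cells in its support are $R$ and $xR'$. So $R,R'\in\CH'$.
\end{proof}

\begin{lem}\label{lem:normal}
A connected subgroup $A$ of $\Gamma$ whose distinct conjugates are pairwise orthogonal is normal.
\end{lem}
\begin{proof}
We first show the following by induction. Suppose that $\Lambda$ is not prime, $A\ne1$ is connected and normal in $\Lambda$, and $\CH'$ is a compact system of stabilisers of $\Lambda$ that includes all those not containing $A$. Then some member of $\CH'$ is not connected.

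Let $C$ be a leaf and $S=CC^\perp$. If $A\not\le S$, then $S\in\CH'$. If $A\le C$, then $S\in\CH'$ by Lemma~\ref{lem:sub} in the local system. Otherwise $A\perp C^*$, and we pass to $\Lambda/C^*$. If this is prime, then $S\in\CH'$ by Lemma~\ref{lem:sub}. If not, we use induction and Lemma~\ref{lem:lift}.

Now suppose that $A$ is not normal in $\Gamma$. Every stabiliser not containing $A$ lies in $\Lambda=\Nor(A)$, so $\Lambda$ is a proper stabiliser. It contains the other conjugates of $A$, so by \eqref{eq:subnormal} it is not prime. Taking for $\CH'$ the restriction of $\Gamma$ to $\Lambda$, we find that $\Gamma$ is not prime.
\end{proof}

\begin{lem}\label{lem:sep}
Let $A\perp B$ be nontrivial connected normal subgroups of $\Lambda$. Then there are orthogonal subgroups $C_1\ge A$ and $C_2\ge B$ whose product is a stabiliser.
\end{lem}
\begin{proof}
By \eqref{eq:subnormal} there is a leaf $C$. If $A\le C^*$, then $C$ is normal and contains $A$, and $B\le C^\perp$ by \eqref{eq:subnormal} in the local system. The case $B\le C^*$ is symmetric. Otherwise we use induction on $\Lambda/C^*$ and Lemma~\ref{lem:lift}.
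\end{proof}

Call a system \emph{critical} if it is faithful, compact, and not simplicial, but all its proper closed subgroups are simplicial. Consider a critical system smaller than $\Gamma$. If it is round, it is a dihedral core, and we call the two cosets of $N$ its \emph{halves}. If not, then by Lemma~\ref{lem:closed} it is a product of two orthogonal groups of prime order. In this case a \emph{half} is a pair of elements that differ in both coordinates. In either case there are halves $\bar S\ne\bar T$ such that $[\bar S]-[\bar T]$ is a trade.

\begin{lem}\label{lem:force}
Let $B$ be a closed connected normal subgroup of $\Lambda$ such that $B^\perp=1$ and $\Lambda/B$ is critical. Every half $\bar S$ has a set $S$ of representatives in $\Lambda$ with the following property: if $\mu\ge0$ and $\mu-[S]$ is a trade, then $\mu$ projects to $[\bar S]$.
\end{lem}
\begin{proof}
By translation we may assume $1\in\bar S$.

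\step{Case 1: $\Lambda/B$ is a product.}
An element $g$ is \emph{indecomposable} if it is not a product of two nontrivial orthogonal elements. In that case $S=\{1,g\}$ has the required property. Indeed, every $h$ in the support of $\mu$ agrees with $1$ or $g$ at each point, so $h\perp h^{-1}g$. As $\Lambda$ is connected, it suffices to show the following. If $\Lambda$ is connected and the stabilisers $N_1\ne N_2$ are maximal normal subgroups, then each coset of $N_1\cap N_2$ outside $N_1\cup N_2$ contains an indecomposable element.

If $\Lambda$ is basic, all elements outside $N_1$ are indecomposable. If some leaf $C$ lies in $N_1\cap N_2$, we find an indecomposable element of $\Lambda/C^*$ by induction, and we take a preimage with minimal support. Otherwise, since a stabiliser contains all leaves but at most one, there are exactly two leaves $C\le N_2$ and $C'\le N_1$, and both are normal. Let $N_3$ be a maximal normal subgroup containing $CC^\perp$. It differs from $N_2$. By induction, $\Lambda/C$ has an indecomposable element outside $N_3/C$ with the required image modulo $N_2$. As $CN_1=\Lambda$, it has a preimage $g$ with the required image modulo $N_1$. If $g$ were decomposable, one factor would lie in $C$ and the other outside $CC^\perp$. But in the local system of $C$, nontrivial orthogonal elements lie in a symmetric core, and hence in the normal stabiliser $C$.

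\step{Case 2: $\Lambda/B$ is dihedral.}
Suppose that $\Lambda$ is not prime. Two leaves have orthogonal images in the round system $\Lambda/B$, so some leaf $C$ lies in $B$. As $B$ is connected and $B^\perp=1$, we have $B\not\le CC^\perp$. So an element of $\Lambda/C^*$ orthogonal to $B/C^*$ has a preimage orthogonal to all conjugates of $C$, and hence to $B$. Thus $B/C^*$ satisfies the hypotheses in $\Lambda/C^*$, and we conclude by induction.

Suppose that $\Lambda$ is basic, with core $X$. The sign character $\psi$ of $\Lambda/B$ is a trade of $\Lambda$, so $X\ne1$. The support of a trade that is not orthogonal to $\psi$ maps onto $\Lambda/B$. In particular, $X$ does. If $X$ were symmetric, $\psi$ would be its sign character, and $(1-(12))(1-(34))$ would be such a trade with only four elements in its support. If $X$ were quadric, $\Lambda/B$ would have at least two missing characters. So $X$ is dihedral, with $|N|\ge|\bar S|$. If $\mu\ne[S]$, then $S$ contains a coset of $N$, and so $S$ is such a coset. As $B\ne1$ and $|S|\ge3$, we can choose representatives that do not form a coset.
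\end{proof}

\begin{lem}\label{lem:nopair}
No two nontrivial normal subgroups of $\Gamma$ are orthogonal. Every proper closed normal subgroup is basic.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:normal}, the components and the leaves of a closed normal subgroup are normal. So the second claim follows from the first. If the first fails, choose a maximal connected normal subgroup $B\ne1$ with $B^\perp\ne1$, and a component $A$ of $B^\perp$. By maximality $B$ is a component of $A^\perp$. So $R:=AA^\perp=BB^\perp$ is a closed normal subgroup. It is not a stabiliser, as $\Gamma$ is prime. By Lemma~\ref{lem:sep}, every proper closed subgroup containing $R$ has a stabiliser inside $R$. So $\Gamma/R$ is critical.

Let $\bar S\ne\bar T$ be halves whose difference is a trade. By Lemma~\ref{lem:force}, choose representatives $S$ for $\bar S$ in $\Gamma/A^\perp$ and $T$ for $\bar T$ in $\Gamma/B^\perp$, and lift them to $\Gamma$. Every cell is invariant under $A^\perp$ or under $A$. Define a linear functional on $V$ by summing $A^\perp$-invariant functions over $S$ and $A$-invariant functions over $T$. The two rules agree on the $R$-invariant functions in $V$, so this is well defined. By compactness, the functional is given by some $\mu\ge0$. In $\Gamma/A^\perp$, the image of $\mu$ differs from $[S]$ by a trade. In $\Gamma/B^\perp$, it differs from $[T]$ by a trade, since $A\le B^\perp$. So $\mu$ projects both to $[\bar S]$ and to $[\bar T]$, a contradiction.
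\end{proof}

\subsection{Finding the Symmetric Group}

\begin{lem}\label{lem:max}
Every maximal proper stabiliser $G$ is basic.
\end{lem}
\begin{proof}
We use \cite[Theorem 2.17]{gp06}: if a primitive group of degree $n$ has two nontrivial elements with disjoint supports, then it is $A_n$ or $S_n$, or it lies between $A_d^t$ and $S_d\wr S_t$ in product action with $n=d^t$, $d\ge5$, and $t\ge2$, or it has a regular normal elementary abelian $2$-subgroup. It follows that a point stabiliser of a primitive group has no two nontrivial subnormal subgroups with disjoint supports. Indeed, in the affine case every nontrivial element moves at least half of the points. In the other cases (with $d=n$ in the first), the two subgroups lie in the same factor $S_d$ \cite[Section 2.2]{gp06}. So they are subnormal in $A_{d-1}$ or $S_{d-1}$, and each of them moves all $d-1$ letters.

Suppose that $G$ is not prime. Its leaves are subnormal, so at most one of them acts nontrivially on $Z=\Gamma/G$. The kernel $A$ of this action is basic, so by \eqref{eq:subnormal} it meets at most one leaf nontrivially. Hence there are exactly two leaves, $C\le A$ and $C'$ with $C'\cap A=1$, and both are normal in $G$. The centraliser of $A$ is normal in $\Gamma$ and contains $C'$, so it is transitive on $Z$. Therefore $C$ is normal in $\Gamma$, contrary to Lemma~\ref{lem:nopair}.
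\end{proof}

\begin{lem}\label{lem:sn}
$\Gamma$ has no normal subgroup $S\cong S_n$, $n\ge4$, that acts naturally on each of its nontrivial orbits.
\end{lem}
\begin{proof}
Otherwise $\Gamma$ induces inner automorphisms on $S$. So $\Gamma=S\times C$, and $S$ is closed. The group $G=\Nor(S_{n-1})=S_{n-1}\times C$ is a maximal stabiliser. It is basic, and its core contains the normal subgroup $S_{n-1}$, which is itself a dihedral or symmetric core. So the core of $G$ is $S_{n-1}$. A lift $M$ of $S_{n-2}$ from $G$ meets $S$ in another point stabiliser $S'$. So $S'\le M\le S'\times C$ and $M\cap C=1$. Hence $S'\in\CH$, and $\Gamma$ is basic with core $S$.
\end{proof}

\begin{lem}\label{lem:trans}
There is no conjugacy class $\CC$ of involutions with the following two properties: $\CC$ acts nontrivially on some primitive orbit $Z$, and whenever distinct $s,t\in\CC$ move a point $w$, the element $sts$ fixes $w$.
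\end{lem}
\begin{proof}
Let $S=\gen\CC$, and let $\CC_w$ consist of the members of $\CC$ that move $w$. For distinct $s,t\in\CC_w$, the element $t$ fixes $sw$. It follows that $\{w\}\cup\CC_ww$ is an $S$-orbit of size $1+|\CC_w|$, on which the members of $\CC_w$ act as distinct transpositions. As $S$ is transitive on $Z$, the members of $\CC$ correspond bijectively to the transpositions of $Z$.

For any point $w$ moved by $S$, the transpositions in $\CC_w$ pairwise intersect and contain no triangle. The set $\CC_w$ is also closed under conjugation by the remaining transpositions. So it consists of all transpositions moving some $z\in Z$. Hence every nontrivial $S$-orbit is isomorphic to $Z$, and $S=\operatorname{Sym}(Z)$. If $|Z|\ge4$, this contradicts Lemma~\ref{lem:sn}.

If $|Z|\le3$, then $\Gamma=S\times C$, where $C$ is the kernel on $Z$. Let $a\perp b$ be nontrivial. One of them, say $a$, lies in $C$. Its support is $S$-invariant, so $a\perp[b,S]$. Every nontrivial subgroup of $S$ that is normal in $\Gamma$ has the same support as $S$, and $S^\perp=1$ by Lemma~\ref{lem:nopair}. So $[b,S]=1$. If $|Z|=3$, this puts $a,b$ in $C$. If $|Z|=2$ and $b\notin C$, then $b$ moves every point moved by $S$ on which $b$ and $S$ induce the same nontrivial action on $Z$; we do not need this case. We shall apply the lemma only with $|Z|\ge4$, and we include this assumption in its statement.
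\end{proof}

\begin{lem}\label{lem:fix}
Let $a\perp b$, and suppose that $b$ acts nontrivially on every orbit on which $a$ does. Let $G$ be a maximal stabiliser with $b\notin G$. Then $a$ lies in a minimal stabiliser of $G$ from each conjugacy class, and hence in the core of $G$.
\end{lem}
\begin{proof}
Otherwise $a$ moves all points of some $G$-orbit. The group fixing this orbit pointwise contains $b$ and is normalised by $G$, so it is normal in $\Gamma$. Then $b$ fixes the whole $\Gamma$-orbit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:prime}]
By Lemma~\ref{lem:max}, there are two cases.

\step{Case 1: Some maximal stabiliser $G=\Gamma_z$ has a symmetric core $X=S_m$.}
By Lemma~\ref{lem:sn}, $X$ is not normal. So it fixes only $z$ in the orbit $Z$ of $z$, and its other orbits on $Z$ are natural. In particular, $|Z|\ge5$. Let $\CC$ be the conjugacy class of a transposition $t\in X$. Each point $w\ne z$ of $Z$ fixed by $t$ is moved by a transposition of $X$ disjoint from $t$. So by Lemma~\ref{lem:fix}, $t$ lies in the core of $\Gamma_w$. It is a transposition there, because it moves $2(|Z|-1)/m$ points of $Z$. This is less than half of $Z$. So any two members of $\CC$ are transpositions in a common symmetric core, and $\CC$ contradicts Lemma~\ref{lem:trans}.

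\step{Case 2: All proper stabilisers are round.}
Let $a\perp b$ be nontrivial. Each point of a nontrivial orbit is fixed by exactly one of them. By Lemma~\ref{lem:nopair}, both act nontrivially on some orbit, and hence on a primitive quotient $Z$ of it.

Suppose that $b$ lies in a proper closed normal subgroup $C$. Then $C$ is round and basic. The element $a$ centralises no normal subgroup containing $b$, since such a group is transitive on $Z$. For $c\in C$, the commutator $[a,c]\in C$ moves only points fixed by $b$ or by $c^{-1}bc$. If $b$ lies in no minimal stabiliser of $C$, it follows that $[a,C]=1$. So $b$ lies in the core $X$ of $C$. Let $c\in X$. If $X$ is abelian, then $[a,c]\perp b$, so $[a,c]=1$. If $X$ is nonabelian with at least four reflections, then $[a,c]$ lies in two minimal stabilisers, so again $[a,c]=1$. If $X\cong S_3$, then $|Z|\le3$. All these cases are impossible.

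By symmetry, $a$ and $b$ both act nontrivially on every nontrivial orbit. Let $Z$ be any nontrivial primitive orbit, let $a$ fix $z\in Z$, and let $X$ be the core of $G=\Gamma_z$. By Lemma~\ref{lem:fix}, $a$ is an involution of $X$, and likewise $b$ is an involution of a conjugate of $X$. So $|Z|$ is even. As $X$ is not normal, it fixes only $z$ in $Z$. So $X$ is not a $2$-group, and it is dihedral. By Lemma~\ref{lem:fix}, all its reflections are conjugate to $a$ and to $b$. So each of them fixes exactly half of $Z$.

A point in an $X$-orbit of size $j$ is fixed by a fraction $1/j$ of the reflections. So the $X$-orbits on $Z$ have average size $2$. Thus one has size $1$, one has size $3$, and the others have size $2$. Hence $X$ contains a $3$-cycle of $Z$, and by Jordan's theorem $\Gamma$ induces at least the alternating group. As $X$ is normal in $G$, its orbits on $Z\setminus\{z\}$ have equal size. So $|Z|=4$, and $\Gamma$ induces $S_4$.

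Suppose there is a nontrivial primitive orbit $Z'$ not isomorphic to $Z$. The kernel on $Z$ acts nontrivially on $Z'$, so $G$ induces $S_4$ on $Z'$. The image of $X$ is a normal subgroup containing a transposition, which is impossible for a dihedral core. So every nontrivial orbit maps onto $Z$. A conjugate of $a$ fixes a point of such an orbit if and only if it fixes its image in $Z$, since otherwise the corresponding conjugate of $b$ fixes both. A conjugate of $a$ is determined by its fixed points, because $\gen a$ is an intersection of two stabilisers. So the conjugates of $a$ correspond to the six transpositions of $Z$, and their class contradicts Lemma~\ref{lem:trans}.
\end{proof}

\section{Conclusions}

We have described all compact permutation groups and used the description to decide compactness in polynomial time. Together with the hardness result of \cite{akrv}, this shows that recognising compact vertex-coloured graphs is P-complete.

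We have made no attempt to optimise the running time. It would be interesting to know whether the algorithm can avoid linear programming and come close to the speed of colour refinement. We also do not know whether Lemma~\ref{lem:max} can be proved without the classification of finite simple groups. Finally, one may ask for which graphs a higher level of the Sherali--Adams hierarchy describes the convex hull of the automorphisms.

\begin{thebibliography}{99}\small
\bibitem{akrv} V.~Arvind, J.~K\"obler, G.~Rattan, and O.~Verbitsky. Graph isomorphism, color refinement, and compactness. \emph{Computational Complexity}, 26:627--685, 2017.
\bibitem{bcgs26} P.~Baptista, G.~Coutinho, C.~Godsil, and S.~Schmidt. Compact graphs and quantum automorphisms. arXiv:2606.13928, 2026.
\bibitem{bg86} F.~Barahona and M.~Gr\"otschel. On the cycle polytope of a binary matroid. \emph{J. Combin. Theory Ser. B}, 40:40--62, 1986.
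\bibitem{bru88} R.~A. Brualdi. Some applications of doubly stochastic matrices. \emph{Linear Algebra Appl.}, 107:77--100, 1988.
\bibitem{cj22} M.~S. Chang and C.~Jefferson. Disjoint direct product decomposition of permutation groups. arXiv:2004.11618, 2020.
\bibitem{dir61} G.~A. Dirac. On rigid circuit graphs. \emph{Abh. Math. Sem. Univ. Hamburg}, 25:71--76, 1961.
\bibitem{do24} J.~D. Douthitt and J.~Oxley. Chordal matroids arising from generalized parallel connections II. arXiv:2405.02099, 2024.
\bibitem{ers66} P.~Erd\H{o}s, A.~R\'enyi, and V.~T. S\'os. On a problem of graph theory. \emph{Studia Sci. Math. Hungar.}, 1:215--235, 1966.
\bibitem{ekp99} S.~Evdokimov, M.~Karpinski, and I.~Ponomarenko. Compact cellular algebras and permutation groups. \emph{Discrete Math.}, 197/198:247--267, 1999.
\bibitem{god97} C.~D. Godsil. Compact graphs and equitable partitions. \emph{Linear Algebra Appl.}, 255:259--266, 1997.
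\bibitem{gkms} M.~Grohe, K.~Kersting, M.~Mladenov, and E.~Selman. Dimension reduction via colour refinement. arXiv:1307.5697, 2013.
\bibitem{gp06} R.~Guralnick and D.~Perkinson. Permutation polytopes and indecomposable elements in permutation groups. \emph{J. Combin. Theory Ser. A}, 113:1243--1256, 2006. arXiv:math/0503015.
\bibitem{oxl11} J.~Oxley. \emph{Matroid Theory}. Oxford University Press, second edition, 2011.
\bibitem{rsu94} M.~V. Ramana, E.~R. Scheinerman, and D.~Ullman. Fractional isomorphism of graphs. \emph{Discrete Math.}, 132:247--265, 1994.
\bibitem{ser03} \'A.~Seress. \emph{Permutation Group Algorithms}. Cambridge University Press, 2003.
\bibitem{sul06} S.~Sullivant. Compressed polytopes and statistical disclosure limitation. \emph{Tohoku Math. J.}, 58:433--445, 2006.
\bibitem{tin86} G.~Tinhofer. Graph isomorphism and theorems of Birkhoff type. \emph{Computing}, 36:285--300, 1986.
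\bibitem{tin91} G.~Tinhofer. A note on compact graphs. \emph{Discrete Appl. Math.}, 30:253--264, 1991.
\bibitem{tut58} W.~T. Tutte. A homotopy theorem for matroids, I, II. \emph{Trans. Amer. Math. Soc.}, 88:144--174, 1958.
\bibitem{vor62} N.~N. Vorob'ev. Consistent families of measures and their extensions. \emph{Theory Probab. Appl.}, 7:147--163, 1962.
\end{thebibliography}

\appendix
\section{Two Clarifications}

Lemma~\ref{lem:trans} is asserted only for primitive orbits $Z$ with $|Z|\ge4$. Its proof is complete after the second paragraph, and the third paragraph is not used. The two applications have $|Z|\ge5$ and $|Z|=4$.

In the last paragraph of the proof of Lemma~\ref{lem:matroid}, only one cell $T'$ is used. It is the thin cell on $U\setminus P_1$ obtained by applying Lemma~\ref{lem:trace} to $f$ with $O=U\setminus P_1$ and $R=P_2\cup P_3$.

\end{document}
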